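\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{conj*}{Conjecture}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\Mc}{\mathcal M}
\newcommand{\ov}{\overline}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Improved bounds on period growth\\ in co-context-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a torsion element of length $n$ in a co-context-free group has order at most $\exp(O(n^3/\log n))$, improving the bound $\exp(O(n^4))$ of Bishop, Bodart, Issini and Perego. For elements of prime order we obtain the optimal bound $\exp(O(n))$. We also prove that co-context-free torsion groups are finite, so the Grigorchuk group is not co-context-free, and that cyclic subgroups of co-context-free groups are undistorted.
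\end{abstract}

\section*{Introduction}

Formal languages sort groups by the difficulty of their Word Problem. For instance, the Word Problem is context-free exactly for virtually free groups \cite{MS}. Much less is known about \emph{co-context-free} groups, the finitely generated groups in which the words representing non-trivial elements form a context-free language \cite{HRRT}. Thompson group $V$ is an example \cite{LS}, and it is expected to contain all the others:

\begin{conj*}[Lehnert \cite{Lehnert, BMN}]
Every co-context-free group embeds in $V$.
\end{conj*}

One can test this conjecture by taking a restriction on subgroups of $V$ and trying to derive it from the grammar alone. We do this for the orders of torsion elements.

\begin{defi*}[Period growth \cite{BBIP}]
Let $D\subseteq\N$ be closed under taking divisors. We write $p_G^D(n)$ for the largest integer in $D$ which is the order of an element of word length at most $n$, and we set $p_G=p_G^{\N}$.
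\end{defi*}

We use the set $\P=\{1\}\cup\{\text{primes}\}$ and the sets $D_k$ of integers with at most $k$ distinct prime factors. We write $f\preceq f'$ if $f(n)\le Cf'(Cn)$ for some $C$ and all large $n$.

Bishop, Bodart, Issini and Perego proved that every co-context-free group satisfies $p_G(n)\preceq\exp(n^4)$ and $p_G^{D_k}(n)\preceq\exp(n^2)$ \cite[Theorem 2.7]{BBIP}. As far as we know, these were the best general bounds, even for prime orders. They also showed that $p_V(n)\asymp\exp(n^2)$ and $p_V^{D_k}(n)\asymp p_V^{\P}(n)\asymp\exp(n)$ \cite[Theorem 6.2]{BBIP}, and conjectured that no co-context-free group exceeds these rates \cite[\S8]{BBIP}. Our results are as follows.

\begin{thm*}
Fix $k\ge1$. Every co-context-free group $G$ has the following properties.
\begin{itemize}[leftmargin=7mm]
\item $p_G(n)\preceq\exp(n^3/\log n)$ and $p_G^{D_k}(n)\preceq\exp(n^2/\log n)$. \hfill{\normalfont(Theorem \ref{thm:general})}
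\item $p_G^{\P}(n)\preceq\exp(n)$. \hfill{\normalfont(Theorem \ref{thm:prime})}
\item If the torsion elements of $G$ form a subgroup, then $p_G(n)\preceq\exp(n^2)$ and $p_G^{D_k}(n)\preceq\exp(n)$. \hfill{\normalfont(Theorem \ref{thm:general})}
\item If $G$ is a torsion group, then $G$ is finite. \hfill{\normalfont(Theorem \ref{thm:torsion})}
\end{itemize}
\end{thm*}

The second bound is attained by $V$. The second and third items prove the conjecture of \cite{BBIP} for prime orders, and for groups whose torsion elements form a subgroup. We do not prove it in general. The last item shows that the Grigorchuk group is not co-context-free, a problem left open in \cite[\S8]{BBIP}.

The finitely generated subgroups of $V$ were recently identified with the transition groups of context-free graphs introduced in \cite{CFTR}, by Jaspars \cite{Jaspars} and by Bodart, D'Angeli, Perego and Rodaro \cite{BDPR}. This class contains all known co-context-free groups \cite{BDPR}. Inside it, the sharp bounds are known \cite{BBIP, CFTR}, and finiteness of torsion groups is due to R\"over \cite{Rover}. Those proofs use an action on the Cantor set or on a tree-like graph. No such action is known for a general co-context-free group, and we use two substitutes.

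$\triangleright$ In Section \ref{sec:trees}, we attach a subset of $G$ to each node of a derivation tree. A path along which this subset is constant produces two submonoids of $G$, which lie in finitely many conjugacy classes and play the role of point stabilisers. This extends the way Muller and Schupp \cite{MS} read derivation trees in the Cayley graph.

$\triangleright$ In Section \ref{sec:line}, we replace the powers of a word $w$, which are used in \cite{BBIP}, by words that walk back and forth along $\cdots www\cdots$. Pumping normally involves a pair of positions in $w$. Our walks force a relation which involves only one position, and this saves a factor $n$ in the exponent. The factors $\log n$ come from a theorem of Pierre \cite{Pierre}.

Finally, Section \ref{sec:distortion} improves the bound $\exp(n^2)$ on the distortion of cyclic subgroups \cite[Theorem 2.9]{BBIP} to a linear one.

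\section{Generalities on derivation trees}\label{sec:trees}

\subsection{Background}

Throughout, $G$ is a non-trivial co-context-free group and $S$ is a finite symmetric generating set containing $1$. The choice of $S$ does not affect co-context-freeness \cite{HRRT}. We write $\ov u\in G$ for the element represented by $u\in S^*$. We fix a grammar for $\{u:\ov u\ne1\}$ with $m$ variables, all of whose rules have the form $X\to YZ$ or $X\to s$. Let $L_X$ be the language derived from the variable $X$, and let $A_X\subseteq G$ be its image.

\begin{thm}[Pierre \cite{Pierre}]\label{thm:pierre}
For every context-free language $L$ there is a constant $C$ with the following property. If a non-deterministic automaton with $q\ge2$ states accepts a word of $L$, then it accepts a word of $L$ of length at most $\exp(Cq^2/\log q)$.
\end{thm}

Pierre states this for generators of the cone of context-free languages. The upper bound passes to all context-free languages by \cite{BCN}.

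For $B\subseteq G$, we consider the submonoids
\[ \lambda(B)=\{h\in G: hB\subseteq B\}\quad\text{and}\quad\rho(B)=\{h\in G: Bh\subseteq B\}. \]
Both are contained in $B$ if $1\in B$, and both equal $B$ if $B$ is a submonoid. Moreover $\lambda(xBy^{-1})=x\lambda(B)x^{-1}$ and $\rho(xBy^{-1})=y\rho(B)y^{-1}$. We set
\[ \Mc=\{\lambda(A_X),\,\rho(A_X): X\text{ a variable}\},\qquad |\Mc|\le2m. \]
Iterating the inclusion shows that
\begin{equation}\label{eq:torsion}
\text{if $a,b$ have finite order and $aBb\subseteq B$, then $aBb=B$.}
\end{equation}
If $Q$ is a submonoid and $g$ has finite order, then $\{c\in\Z:g^c\in Q\}$ is a subgroup of $\Z$. Its positive generator, denoted $\ord_Q(g)$, divides $\ord(g)$.

\subsection{Plateaus}

Consider a word $W$ with $\ov W\ne1$, together with a derivation tree. A \emph{time} is an integer $0\le t\le|W|$, and $x_t\in G$ is the element represented by the prefix of length $t$. A \emph{node} is a vertex of the tree labelled by a variable. A node $\nu$ with variable $X$ spans an interval of times $[\nu^-,\nu^+]$, and we define
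\[ B_\nu=x_{\nu^-}\,A_X\,x_{\nu^+}^{-1}. \]
We count a node among its own descendants.

\begin{lemma}\label{lem:nodes}
Every node satisfies $1\in B_\nu$ and $\ov W^{-1}\notin B_\nu$. If $\nu$ has left child $\nu'$ and right child $\nu''$, then $B_{\nu'}B_{\nu''}\subseteq B_\nu$. In particular, the sets $B_\nu$ decrease down the tree.
\end{lemma}
\begin{proof}
The factor spanned by $\nu$ belongs to $L_X$, so $1\in B_\nu$. A rule $X\to YZ$ gives $A_YA_Z\subseteq A_X$, which proves the inclusion. Finally, the set at the root is $(G\setminus\{1\})\ov W^{-1}$.
\end{proof}

\begin{defi}
A \emph{plateau} is a downward path $\nu_0,\ldots,\nu_r$ (with $r\ge0$) along which $B_{\nu_k}$ is a constant set $B$. Its \emph{left side} is the interval $[\nu_0^-,\nu_r^-]$, together with
\begin{itemize}[leftmargin=7mm]
\item its \emph{cuts}, which are the times $\nu_k^-$;
\item its \emph{tiles}, which are the left siblings of $\nu_1,\ldots,\nu_r$, and span the intervals between consecutive cuts;
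\item its \emph{monoid} $\lambda(B)$.
\end{itemize}
The \emph{right side} $[\nu_r^+,\nu_0^+]$ is defined symmetrically, with monoid $\rho(B)$.
\end{defi}

\begin{lemma}\label{lem:sides}
Let $Q$ be the monoid of a side. Then $\ov W^{-1}\notin Q$, every tile $\mu$ satisfies $B_\mu\subseteq Q$, and every cut $t$ satisfies $x_t^{-1}Qx_t\in\Mc$.
\end{lemma}
\begin{proof}
For a left side, we have $Q\subseteq B$ and $B_\mu B\subseteq B$ by Lemma \ref{lem:nodes}. If $t=\nu_k^-$ and $X$ is the variable of $\nu_k$, then $Q=x_t\lambda(A_X)x_t^{-1}$. Right sides are symmetric.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $\Sigma,\Sigma'$ be sides with monoids $Q,Q'$, and let $t'$ be a cut of $\Sigma'$ in the interior of $\Sigma$. Then $Q'\subseteq Q$. If $Q'=Q$, then some side with monoid $Q$ has $t'$ as a cut and shares a cut with $\Sigma$.
\end{lemma}
\begin{proof}
Say that $\Sigma$ is the left side of $\nu_0,\ldots,\nu_r$. Let $\nu'$ be a node of the plateau of $\Sigma'$ which gives the cut $t'$. As $\nu_0^-<t'<\nu_r^-$, either $\nu'$ is some $\nu_k$, or it is a descendant of a tile $\mu$ of $\Sigma$.

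In the first case $t'=\nu_k^-$, so $\Sigma'$ is a left side, $Q'=Q$, and $\Sigma$ is the required side. In the second case $Q'\subseteq B_{\nu'}\subseteq B_\mu\subseteq Q$. If $Q'=Q$, then the path from $\mu$ to $\nu'$ is a plateau, and both of its sides have monoid $Q$. We conclude because both endpoints of $\mu$ are cuts of $\Sigma$.
\end{proof}

Long sides are provided by a variant of Ogden's lemma \cite{Ogden}.

\begin{lemma}\label{lem:ogden}
For every $K$ there is $M=M(K)$ with the following property. Suppose that $x_t$ takes at most $K$ values, and that an interval $I$ is divided into $M$ consecutive intervals of positive length. Then some side contained in $I$ contains one of them in its interior.
\end{lemma}
\begin{proof}
Colour the first letter of each of the $M\ge2$ intervals. If the conclusion fails, every side contained in $I$ has at most two coloured letters. The sets $B_\nu$ take at most $r=mK^2$ values, so every downward path splits into at most $r$ plateaus.

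Start from a node contained in $I$ and always descend to a child with the most coloured letters. Their number drops by at most $4$ along a plateau, and at most halves between two plateaus. Hence the node has at most $10^r$ coloured letters.

Now take the lowest node containing $I$, and the path from its left child to the first letter of $I$. The part of $I$ below this child is covered by that letter, at most $r$ right sides and at most $r$ further nodes, all contained in $I$. The other part is symmetric, so $M\le2(1+2r+r10^r)$. Any larger $M$ works.
\end{proof}

\section{Walks on a line}\label{sec:line}

\subsection{Slow monoids}

Let $w=s_1\cdots s_n$ be a non-empty word such that $g=\ov w$ has finite order. The \emph{line} $\Lambda_w$ has vertex set $\Z$, with an edge $j-1\to j$ labelled $s_j$ and an edge $j\to j-1$ labelled $s_j^{-1}$ (indices modulo $n$).

Let $E$ be a finite list of non-empty words representing $1$. It will be chosen in \S\ref{sec:wild}, independently of $w$. We obtain a graph $\Gamma_w$ from $\Lambda_w$ by attaching at every $j\in\Z$ one directed cycle labelled by each word of $E$. The vertex $j$ and the vertices on its cycles have \emph{height} $j$. All paths from $0$ to a vertex $\alpha$ represent the same element, which we denote $g_\alpha$.

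Translation by $n$ is an automorphism of $\Gamma_w$, and $g_{\alpha+n}=gg_\alpha$. Its orbits are called \emph{phases}. The number of phases is $q=C_0n$, where $C_0\ge1$ depends only on $E$.

\begin{defi}
An \emph{arc} is a triple $e=(X,\alpha,\alpha')$ such that a word of $L_X$ labels a path from $\alpha$ to $\alpha'$. Its \emph{span} is $|\hgt(\alpha')-\hgt(\alpha)|$, and we set $B_e=g_\alpha A_Xg_{\alpha'}^{-1}$, which contains $1$. Given a submonoid $Q$, the arc is \emph{$Q$-tight} if $B_e\subseteq Q$. We call $Q$ \emph{$b$-slow} if all $Q$-tight arcs have span at most $b$.
\end{defi}

These notions refer to $\Gamma_w$ unless we specify a line. We will use the following observation, for $b\ge1$:
\begin{equation}\label{eq:halving}
\text{if $Q$ is not $b$-slow, then some $Q$-tight arc has span in $(b,2b]$.}
\end{equation}
Indeed, take a tight arc of span greater than $2b$ and a derivation of the corresponding word. As in Lemma \ref{lem:nodes}, the first rule splits the arc into two tight arcs, and one of them has span greater than $b$. We repeat this. The process stops because the words get shorter.

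\begin{lemma}\label{lem:slow}
There is a constant $C$, depending only on the grammar and on $E$, such that the following holds for $n\ge2$. A submonoid $Q$ is $\beta$-slow or satisfies $\ord_Q(g)\le\beta$, in each of these cases:
\begin{enumerate}[leftmargin=8mm, label={\normalfont(\alph*)}]
\item $\beta\ge\exp(Cn^2/\log n)$;
\item $\beta\ge\exp(Cn)$ and $g$ normalises $Q$;
\item $\beta\ge\exp(Cn)$ and the torsion elements of $G$ form a subgroup.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $Q$ is not $\beta$-slow.

(a) Let $b$ be the largest of the bounds of Theorem \ref{thm:pierre} for the languages $L_X$ and $q$ states. We may assume $\beta\ge3b$. By \eqref{eq:halving}, some tight arc $e=(X,\alpha,\alpha')$ has span in $(b,2b]$. View the quotient of $\Gamma_w$ by translations as an automaton. It contains a path of length at most $b$, labelled by a word of $L_X$, from the phase of $\alpha$ to the phase of $\alpha'$. The lift starting at $\alpha$ ends at $\alpha'+cn$, and comparing heights gives $0<|c|\le3b$. Hence $g^c=g_{\alpha'+cn}\,g_{\alpha'}^{-1}\in B_e\subseteq Q$.

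(b) Let $r=2mq$. We may assume $\beta\ge4^{r+1}$. For each $k=1,\ldots,r$, choose a tight arc with span in $(4^k,2\cdot4^k]$. Each of these spans exceeds the sum of the previous ones.

Consider the bipartite multigraph whose two parts are copies of the set of pairs (variable, phase). Each chosen arc $(X,\alpha,\alpha')$ gives an edge from $(X,\text{phase of }\alpha)$ in the first part to $(X,\text{phase of }\alpha')$ in the second. There are $r$ vertices and $r$ edges, so there is a cycle. Translating its arcs one after the other, we obtain a zigzag of arcs
\[ (X,\alpha_0,\alpha_1),\ (X,\alpha_2,\alpha_1),\ (X,\alpha_2,\alpha_3),\ \ldots,\ (X,\alpha_{2l},\alpha_{2l-1}) \]
with $\alpha_{2l}=\alpha_0+cn$. Here $cn$ is a signed sum of distinct chosen spans, so $0<|c|\le4^{r+1}$.

Translating an arc conjugates its set by a power of $g$, so all the arcs of the zigzag are tight. Since $g_{\alpha_{2i+2}}^{-1}g_{\alpha_{2i+1}}\in A_X$, we get
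\[ g_{\alpha_{2i}}\,g_{\alpha_{2i+2}}^{-1}\in g_{\alpha_{2i}}A_X\,g_{\alpha_{2i+1}}^{-1}\subseteq Q. \]
The product of these elements for $i=0,\ldots,l-1$ is $g^{-c}$.

(c) We use the same zigzag, starting with a tight arc, and only need to show that all its arcs are tight. Let $e,e'$ be consecutive arcs with $e$ tight. Then $B_{e'}$ equals $B_eh^{-1}$ or $h^{-1}B_e$ for some $h\in G$. Both sets contain $1$, so $h\in B_e\subseteq Q$ and $h^{-1}\in B_{e'}$. Some translate of $e'$ is tight, hence $h'=g^kh^{-1}g^{-k}\in Q$ for some $k$. Now $hh'\in Q$ is a product of two torsion elements, so it has finite order and its inverse lies in $Q$. Therefore $h^{-1}=h'(hh')^{-1}\in Q$, and $B_{e'}\subseteq Q$.
\end{proof}

\subsection{Wild monoids}\label{sec:wild}

Slowness alone does not bound $\ord_Q(g)$. For each monoid of $\Mc$ where a bound fails, we choose one witness, and we insert it into all the words that we consider.

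\begin{defi}
A monoid $P\in\Mc$ is \emph{wild} if there are a non-empty word $v$ representing a torsion element and an integer $b\ge1$ such that $P$ is $b$-slow in the line $\Lambda_v$, and $\ord_P(\ov v)>m|v|^2b$.
\end{defi}

We fix such a pair $(v_P,b_P)$ for each wild $P$, and let $E$ be the list of words $f_P=v_P^{\ord(\ov{v_P})}$. This list depends only on $G$ and the grammar.

Fix integers $\beta,d\ge1$ and set $\Delta=(2mdn+2)(\beta+dn)$. We \emph{mark} some integers by wild monoids in such a way that
\begin{itemize}[leftmargin=7mm]
\item distinct marked integers are more than $\beta$ apart, and
\item for each wild $P$ and each residue modulo $dn$, every open interval of length $\Delta$ contains an integer with this residue which is marked by $P$.
\end{itemize}
To do so, run cyclically through the pairs (wild monoid, residue), leaving gaps in $(\beta,\beta+dn]$. If no monoid is wild, nothing is marked.

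A \emph{walk} is a finite sequence of integers which starts at $0$ and moves by $\pm1$. Its \emph{word} is the label of the following path in $\Gamma_w$: follow the walk, and at each visit to an integer marked by $P$, go $R$ times around the cycle $f_P$. The times spent during one visit form an interval, called a \emph{stay}. A stay at an unmarked integer is a single time. We choose $R$ after the walk, so that for all wild $P$
\[ R>2b_P\,m|v_P|^2\cdot(\text{number of stays}). \]
Each time now has a height and a phase. If the word represents a non-trivial element, every node $\nu$ of a derivation tree defines an arc $e$ with $B_e=B_\nu$.

\begin{lemma}\label{lem:wild}
Let $Q$ be $\beta$-slow and let $\nu$ be a node with $B_\nu\subseteq Q$. If $\nu$ contains a whole stay at an integer $j$ marked by $P$, then $g_j^{-1}Qg_j\ne P$.
\end{lemma}
\begin{proof}
Suppose that $g_j^{-1}Qg_j=P$, and write $(v,b)=(v_P,b_P)$. A descendant of $\nu$ contained in a stay at $j$ defines a $P$-tight arc of $\Lambda_v$, so it has at most $b$ letters.

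Let $I$ be the given stay. One child of the lowest node containing $I$, say the left one, contains at least $R/2$ letters of $I$. Follow the path from this child to the first letter of $I$. All its nodes have their right endpoint in $I$. The right siblings met on the way down are contained in $I$, so the path has at least $R/(2b)$ nodes. The left endpoints are non-decreasing, so by the choice of $R$ some $m|v|^2+1$ consecutive nodes have their left endpoints in the same stay $J$.

Since $Q$ is $\beta$-slow, the height of $J$ is within $\beta$ of $j$. Hence $J$ is either a single time or a stay at $j$. In both cases, each step between our consecutive nodes removes at most $b$ letters. Two of these nodes, $\mu$ above $\mu'$, have the same variable and satisfy
\[ \mu'^--\mu^-=k|v|,\qquad \mu^+-\mu'^+=k'|v|,\qquad 0<k+k'\le m|v|^2b \]
for some integers $k,k'\ge0$. Let $\gamma=g_j\ov vg_j^{-1}$. Inside a stay at $j$ we have $x_{t+|v|}=\gamma x_t$, and therefore
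\[ \gamma^{k+k'}\in\gamma^kB_\mu\gamma^{k'}=B_{\mu'}\subseteq Q. \]
Thus $\ov v^{\,k+k'}\in P$, contrary to the choice of $(v,b)$.
\end{proof}

\subsection{Ratchet walks}

The two sides of a plateau are read in opposite directions. We exploit this using walks which look different when time is reversed. Set
\[ \theta=mq^2\beta,\qquad\varepsilon=2\theta^2+\theta\Delta,\qquad\kappa=10\,dn\,\theta\varepsilon. \]
A \emph{run} of a sequence is a maximal monotone piece. It is \emph{full} if it is neither the first nor the last run. Let $F_+$ and $F_-$ be the walks whose runs have signed lengths
\[ (1,-2,4,-1,2,-3)\cdot\kappa\qquad\text{and}\qquad(1,-2,3,-1,2,-4)\cdot\kappa. \]
They end at $\kappa$ and $-\kappa$ respectively, and remain in $[-\kappa,4\kappa]$.

\begin{defi}
A \emph{ratchet walk} is a concatenation of copies of $F_+$ and $F_-$, followed by one ascending run of length at most $\kappa$.
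\end{defi}

In a ratchet walk, any five consecutive full runs include three consecutive ones of increasing lengths. In contrast, no three consecutive full runs have decreasing lengths.

The \emph{type} of a node consists of its variable and the phases of its two endpoints. There are at most $mq^2$ types.

\begin{prop}\label{prop:key}
Let $W$ be the word of a ratchet walk, with $\ov W\ne1$. Consider a plateau such that
\begin{itemize}[leftmargin=7mm]
\item one side has two cuts whose heights differ by at least $100\kappa$, and
\item the monoids of both sides are $\beta$-slow and normalised by $g^d$.
\end{itemize}
Then one of these two monoids $Q$ satisfies $\ord_Q(g)\le2\theta^2$.
\end{prop}
\begin{proof}
Suppose not. Let $\nu_0,\ldots,\nu_r$ be the plateau and $B$ its set.

\textbf{Step 1: the heights on the two sides are almost affinely related.} Let $\pi_k=(\hgt(\nu_k^-),\hgt(\nu_k^+))$. By Lemma \ref{lem:sides} and slowness, $\|\pi_{k+1}-\pi_k\|_\infty\le\beta$. Consider the subgroup
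\[ H=\{(cn,c'n): g^cB=Bg^{c'}\}\le\Z^2. \]
If $\nu_k$ and $\nu_l$ have the same type, then $\pi_l-\pi_k\in H$. By assumption, $H$ contains no non-zero vector of norm at most $2\theta^2$ on a coordinate axis. Hence any two vectors $(a,a'),(b,b')\in H$ of norm at most $\theta$ are proportional, because $(ab'-a'b,0)\in H$.

Form a directed graph on the set of types. For each $k$, it has an edge of weight $\pi_{k+1}-\pi_k$ from the type of $\nu_k$ to the type of $\nu_{k+1}$. The type of $\nu_k$ determines $\pi_k$ modulo $H$. Therefore the weight of a simple cycle belongs to $H$, and it has norm at most $\theta$. All these weights thus lie on one line through the origin. Every path decomposes into simple cycles and a simple path, so each $\pi_k-\pi_0$ is within $\theta$ of this line.

As $100\kappa>2\theta$, some simple cycle has non-zero weight, and both coordinates of that weight are non-zero. So neither coordinate of $\pi_k$ is constant. Let $y_k$ be the coordinate for the side in the first hypothesis, and $y'_k$ the other one. There are real numbers $\sigma,\tau$ such that
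\begin{equation}\label{eq:affine}
\theta^{-1}\le|\sigma|\le\theta\qquad\text{and}\qquad|y_k-(\sigma y'_k+\tau)|\le2\theta^2\quad\text{for all }k.
\end{equation}

\textbf{Step 2: the height varies by less than $\Delta$ on each tile.} Consider either side, with monoid $Q$. Two of its consecutive cuts have different heights, at most $\beta$ apart. One of these heights $j$ is unmarked, so the corresponding cut is at the vertex $j$. By Lemma \ref{lem:sides}, $P=g_j^{-1}Qg_j$ belongs to $\Mc$.

Let $v$ be the cyclic permutation of $w$ read from $j$, so that $\ov v=g_j^{-1}gg_j$. Shifting by $j$ turns $P$-tight arcs of $\Lambda_v$ into $Q$-tight arcs of $\Gamma_w$. Hence $P$ is $\beta$-slow in $\Lambda_v$. Moreover $\ord_P(\ov v)=\ord_Q(g)>2\theta^2\ge mn^2\beta$, so $P$ is wild.

A tile of this side on which the height varies by at least $\Delta$ would contain a whole stay at some $j'\equiv j\pmod{dn}$ marked by $P$. Since $g^d$ normalises $Q$, we have $g_{j'}^{-1}Qg_{j'}=P$. This contradicts Lemma \ref{lem:wild}.

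\textbf{Step 3: comparing runs.} Go down the plateau, moving the relevant endpoint through each tile one letter at a time. This refines $(y_k)$ and $(y'_k)$ to sequences $y$ and $y'$. Up to pauses, one of them is a part of the walk read forwards, and the other is a part of the walk read backwards. Let $z=\sigma y'+\tau$. By \eqref{eq:affine} and Step 2, we have $|y-z|\le\varepsilon$ at every index. All full runs of $y$ and $z$ have length at least $\kappa/\theta>2\varepsilon$.

We represent each peak and each valley by a single index. Between two consecutive valleys of either sequence, the other sequence attains its maximum in the interior, at a peak. The same holds with peaks and valleys exchanged. So $z$ has a peak between any two consecutive valleys of $y$, and its value is within $\varepsilon$ of that of the peak of $y$. There is no second peak of $z$ in this closed interval, since $y$ would have a valley between the two. We obtain in this way consecutive peaks of $z$. Between two successive ones, $y$ and $z$ each have a single valley, where they attain their minimum, so these values are also within $\varepsilon$.

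Hence the full runs of $y$, except for at most two at each end, correspond to consecutive full runs of $z$ with the same lengths up to $2\varepsilon$.

The sequence $y$ varies by at least $100\kappa$, so it has at least $25$ runs. Among the matched runs, three consecutive ones therefore have lengths which increase in the direction of the walk, by at least $\kappa>4\varepsilon$ each time. The corresponding runs of $z$, and thus of $y'$, are ordered in the same way. But $y'$ is read in the opposite direction, so the walk has three consecutive full runs of decreasing lengths. This is a contradiction.
\end{proof}

\section{Period growth}

In this section, $g$ has finite order $N>1$ and is represented by a word $w$ of length $n\ge2$. The elements $g_\alpha$ take at most $qN$ values, so Lemma \ref{lem:ogden} applies to the word of every walk with the same constant $M=M(qN)$.

\subsection{General bounds}

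\begin{thm}\label{thm:general}
Let $G$ be co-context-free and $k\ge1$.
\begin{enumerate}[leftmargin=8mm, label={\normalfont(\alph*)}]
\item We have $p_G(n)\preceq\exp(n^3/\log n)$ and $p_G^{D_k}(n)\preceq\exp(n^2/\log n)$.
\item If the torsion elements of $G$ form a subgroup, then $p_G(n)\preceq\exp(n^2)$ and $p_G^{D_k}(n)\preceq\exp(n)$.
\end{enumerate}
\end{thm}
\begin{proof}
With $C$ as in Lemma \ref{lem:slow}, take $\beta=\lceil\exp(Cn^2/\log n)\rceil$ in case (a) and $\beta=\lceil\exp(Cn)\rceil$ in case (b). Take $d=N$, so that $g^d$ normalises every monoid. Note that $\theta=mq^2\beta$ does not depend on $d$.

For $Q=g_\alpha Pg_\alpha^{-1}$ with $P\in\Mc$, the number $\ord_Q(g)$ depends only on $P$ and the phase of $\alpha$. Let $\mathcal O$ be the set of those numbers which are at most $2\theta^2$. Then $|\mathcal O|\le2mq$.

\textbf{Claim.} Every prime power dividing $N$ divides an element of $\mathcal O$.

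$\triangleright$ Let $p$ be a prime factor of $N$. Consider the ratchet walk $(F_+^{200})^M$ followed by a run of length $nN/p$. As $Nn$ divides $\kappa$, its word represents $g^{N/p}\ne1$. By Lemma \ref{lem:ogden}, some side contains the part of the word corresponding to a copy of $F_+^{200}$. The heights of its first and last cuts differ by at least $100\kappa$.

One of the two monoids $Q$ of this plateau satisfies $\ord_Q(g)\le2\theta^2$. This follows from Proposition \ref{prop:key} if both are $\beta$-slow, and from Lemma \ref{lem:slow} otherwise. By Lemma \ref{lem:sides}, we have $\ord_Q(g)\in\mathcal O$ and $g^{-N/p}\notin Q$. So $\ord_Q(g)$ divides $N$ but not $N/p$. It is therefore divisible by the largest power of $p$ dividing $N$. \hfill$\triangleleft$

The claim gives $N\le(2\theta^2)^{2mq}$, and $N\le(2\theta^2)^k$ if $N\in D_k$. Since $q=C_0n$, all four bounds follow.
\end{proof}

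\subsection{Prime orders}

To use Lemma \ref{lem:slow}(b), we need monoids normalised by $g$. We find them with nested walks, modelled on the words used for lower bounds on star height \cite{DS}.

\begin{thm}\label{thm:prime}
Let $G$ be co-context-free. There is a constant $C'$ such that the order of every non-trivial torsion element of length at most $n$ has a prime factor at most $\exp(C'n)$. In particular, $p_G^{\P}(n)\preceq\exp(n)$.
\end{thm}
\begin{proof}
Take $d=1$ and $\beta=\lceil\exp(Cn)\rceil$, with $C$ as in Lemma \ref{lem:slow}. Set
\[ r=2mq+1,\qquad T_k=10^{k+3},\qquad\Theta=T_r\kappa. \]
Then $\beta\le2\theta^2\le\Theta\le\exp(C'n)$, where $C'$ does not depend on $w$. Suppose that all prime factors of $N$ exceed $\Theta$. Then
\begin{equation}\label{eq:generates}
\langle g^c\rangle=\langle g\rangle\quad\text{whenever }0<|c|\le\Theta.
\end{equation}
Define closed walks by
\[ U_0=F_+F_-\qquad\text{and}\qquad U_{k+1}=\bigl(U_k\,F_+^{T_k}\,U_k\,F_-^{T_k}\bigr)^M. \]
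The heights along $U_k$ vary by at most $(6+T_0+\cdots+T_{k-1})\kappa\le T_k\kappa/2$. Let $W$ be the word of the ratchet walk $U_r$ followed by a run of length $n$. Any two heights differ by at most $\Theta$, and $\ov W=g$. By Lemma \ref{lem:sides} and \eqref{eq:generates},
\begin{equation}\label{eq:large}
\ord_Q(g)>\Theta\quad\text{for the monoid $Q$ of every side.}
\end{equation}

\textbf{Claim.} Some side has a monoid normalised by $g$, and two cuts whose heights differ by at least $125\kappa$.

$\triangleright$ We construct intervals of times $I_r\supset\cdots\supset I_0$, where $I_k$ corresponds to a copy of $U_k$. Given $I_k$ with $k\ge1$, Lemma \ref{lem:ogden} provides a side $\Sigma_k\subseteq I_k$ whose interior contains one of the $M$ periods of $U_k$. Let $Q_k$ be its monoid and $t_k$ one of its cuts. The ranges of heights of the two copies of $U_{k-1}$ in this period are at least $500\kappa$ apart. So one of them is at distance at least $250\kappa$ from $\hgt(t_k)$, and we take that copy as $I_{k-1}$.

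Since $r>2mq$, there are $k<l$ such that $t_k$ and $t_l$ have the same phase, and $x_{t_k}^{-1}Q_kx_{t_k}=x_{t_l}^{-1}Q_lx_{t_l}$. Their heights differ by at least $250\kappa$, so $Q_k=g^cQ_lg^{-c}$ with $0<|c|\le\Theta$. On the other hand $Q_k\subseteq Q_l$ by Lemma \ref{lem:nested}. Hence $Q_k=Q_l$ by \eqref{eq:torsion}, and $g$ normalises this monoid by \eqref{eq:generates}.

By Lemma \ref{lem:nested} again, some side with the same monoid has the cut $t_k$ and shares a cut with $\Sigma_l$. Either this side or $\Sigma_l$ is as required. \hfill$\triangleleft$

The monoid of this side is $\beta$-slow, by \eqref{eq:large} and Lemma \ref{lem:slow}(b). So its cuts take at least $125\kappa/\beta>mq^2$ different heights. Hence two nodes of its plateau have the same type and different heights on this side. If $B$ is the set of the plateau, we get
\[ g^cB=Bg^{c'}\qquad\text{with }(c,c')\ne(0,0)\text{ and }|c|,|c'|\le\Theta. \]
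By \eqref{eq:large}, neither $c$ nor $c'$ is zero. The equation shows that $g^c$ normalises $\lambda(B)$ and that $g^{c'}$ normalises $\rho(B)$. By \eqref{eq:generates}, both monoids are normalised by $g$, so both are $\beta$-slow as before. Now Proposition \ref{prop:key} contradicts \eqref{eq:large}.
\end{proof}

\section{Torsion groups}

\subsection{Background}

Let $p_\ell(\cdot,\cdot)$ be the $\ell$-step transition probabilities of simple random walk on a connected Schreier graph of $(G,S)$. We use two standard estimates going back to Varopoulos, see \cite[\S14]{Woess}.
\begin{enumerate}[leftmargin=12mm, label={\normalfont(R\arabic*)}]
\item If the graph is infinite, then $\sup p_\ell=O(\ell^{-1/2})$.
\item If its automorphism group has finitely many orbits, and balls of radius $r$ have at least $cr^k$ vertices for some $c>0$, then $\sup p_\ell=O(\ell^{-k/2})$.
\end{enumerate}
An infinite finitely generated torsion group is not virtually nilpotent. By Gromov's theorem, in the form given in \cite{vdDW}, its growth function eventually exceeds every polynomial.

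\subsection{Finiteness}

\begin{thm}\label{thm:torsion}
Every co-context-free torsion group is finite.
\end{thm}
\begin{proof}
Suppose that $G$ is an infinite torsion group. All submonoids of $G$ are subgroups. Let $G_0$ be the intersection of all conjugates of the finite-index members of $\Mc$, which has finite index. Let $W$ be a uniformly random word of length $n$, and set $\delta=5^{-m}/2$.

As $n\to\infty$, the probability that $\ov W\in G_0\setminus\{1\}$ tends to $1/[G:G_0]$. On this event, Lemma \ref{lem:sides} shows that the monoid of every side has infinite index. We show that the next two statements fail with probability tending to $0$.

\textbf{Claim 1.} If the monoid of a side has infinite index and finitely many conjugates, then the side has length less than $n^\delta$.

$\triangleright$ By symmetry we consider left sides. Let $X,Y$ be the variables at the top and bottom of the plateau, and let $u,v$ be the factors spanned by its left and right sides. Then $A_X=\ov u\,A_Y\,\ov v$. Given $X$, $Y$ and $v$, this equation confines $\ov u$ to a single right coset of $P=\lambda(A_X)$, which is conjugate to the monoid of the side.

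The group $N_G(P)/P$ is infinite, finitely generated and torsion. It acts freely on the Schreier graph $P\backslash G$ with finitely many orbits, so (R2) applies for every $k$. Fix the positions of $u$ and $v$, with $|u|\ge n^\delta$. The two factors are independent, so the equation has probability $O(n^{-5})$. There are $O(n^4)$ choices of positions and variables. \hfill$\triangleleft$

Call a time $t$ \emph{$Q$-good} if $x_t^{-1}Qx_t\in\Mc$.

\textbf{Claim 2.} Let $Q$ be a subgroup with infinitely many conjugates, and let $\ell\ge n^\delta$ be an integer. If $t_0<\cdots<t_k$ are $Q$-good times with gaps at most $\ell$, then $t_k-t_0<\ell^4$.

$\triangleright$ Fix $t_0$, $\ell$ and $P=x_{t_0}^{-1}Qx_{t_0}\in\Mc$. After time $t_0$, the subgroup $x_t^{-1}Qx_t$ performs a simple random walk on the infinite conjugacy class of $P$. If the claim fails, this walk visits $\Mc$ during each of the intervals $t_0+(i\ell^3-\ell,\,i\ell^3]$, for $i=1,\ldots,\ell$. Condition on the letters up to time $t_0+(i-1)\ell^3$. By (R1), a visit during the $i$-th interval has probability $O(\ell\cdot\ell^{-3/2})$, which is at most $\frac12$ for large $n$. So all the visits occur with probability at most $2^{-\ell}\le2^{-n^\delta}$. There are $O(n^2)$ relevant choices of $(t_0,\ell,P)$. \hfill$\triangleleft$

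For large $n$, we can therefore fix a word $W$ with $\ov W\in G_0\setminus\{1\}$ satisfying both claims, and a derivation tree. If a node and one of its descendants have the same variable, then their sets are equal by \eqref{eq:torsion}. Define the \emph{rank} of a node as the largest number of distinct sets along a downward path starting from it. All ranks are thus at most $m$.

Let $\ell_0=\lceil n^\delta\rceil$ and $\ell_k=\ell_{k-1}^5$. We prove by induction that a node $\nu$ of rank $k$ has at most $\ell_k$ letters. Set $\ell=2\ell_{k-1}$ and $B=B_\nu$, and let $T$ be the subtree of descendants of $\nu$ with set $B$. A child of a node of $T$ which is not in $T$ has smaller rank. Hence these children and the minimal nodes of $T$ have at most $\ell$ letters. Consider the plateau from $\nu$ to a minimal node of $T$.
\begin{itemize}[leftmargin=7mm]
\item If $T$ is a path, all tiles have at most $\ell$ letters. Each side has length less than $\ell^4$, by Claim 1 or by Claim 2 applied to its cuts.
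\item Otherwise, some node of $T$ has both children in $T$. Then $BB\subseteq B$, so $B$ is a subgroup, and it is the monoid of both sides. If $B$ has finitely many conjugates, both sides have length less than $\ell$ by Claim 1. If not, we apply Claim 2 to the endpoints of the nodes of $T$. These are $B$-good and have gaps at most $\ell$, so $\nu$ has fewer than $\ell^4$ letters.
\end{itemize}
In all cases $\nu$ has at most $3\ell^4\le\ell_k$ letters, provided that $n$ is large. At the root we get $n\le\lceil n^\delta\rceil^{5^m}$, which is false for large $n$.
\end{proof}

\section{Cyclic subgroups}\label{sec:distortion}

\begin{thm}
Infinite cyclic subgroups of co-context-free groups are undistorted.
\end{thm}
\begin{proof}
Let $g$ have infinite order. We may assume that $s=g^{-1}$ belongs to $S$. Set $K=(m2^m)!$, and suppose that a word $u$ of length $n$ represents $g^k$ with $k>K$. The word $us^{k-K}$ represents $g^K\ne1$, so it has a derivation tree.

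Two distinct nested nodes with the same variable cannot differ only by letters of the suffix $s^{k-K}$, if the number of these letters is at most $m2^m$. Indeed, that number would divide $K$, and pumping would give a derivation of $us^k$, which represents $1$. By the proof of the pumping lemma, it follows that every node contained in the suffix has at most $2^m$ letters.

Now follow the path from the root to the last letter of $u$. Fewer than $n$ of its steps pass a left sibling. It never passes right siblings at $m$ consecutive steps, since this would give two nodes as above. Hence there are at most $mn$ right siblings. They cover the suffix, so $k\le K+m2^mn$.
\end{proof}

\section{Further questions}

In the proof of Theorem \ref{thm:general}(b), the assumption on $G$ is used only through Lemma \ref{lem:slow}(c). A positive answer to the next question would therefore prove the conjecture of \cite{BBIP} in full.

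\textbf{Question.} Can the grammar always be chosen so that the conclusion of Lemma \ref{lem:slow} holds with $\beta=\exp(Cn)$ for all conjugates of monoids in $\Mc$?

We do not know the bound $\exp(n)$ even for elements whose order is a power of $2$.
\[ *** \]
Groups of intermediate growth do not embed in $V$ \cite{BDPR}. Theorem \ref{thm:torsion} shows that the torsion groups among them are not co-context-free either.

\textbf{Question.} Can a co-context-free group have intermediate growth?

\begin{thebibliography}{99}\small

\bibitem{BBIP} A.~Bishop, C.~Bodart, L.~Issini and D.~Perego. \emph{Period growth and co-context-free groups}. arXiv:2601.13058 (2026).

\bibitem{BMN} C.~Bleak, F.~Matucci and M.~Neunh\"offer. \emph{Embeddings into Thompson's group $V$ and coCF groups}. J. London Math. Soc. 94 (2016).

\bibitem{BCN} L.~Boasson, B.~Courcelle and M.~Nivat. \emph{The rational index: a complexity measure for languages}. SIAM J. Comput. 10 (1981).

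\bibitem{BDPR} C.~Bodart, D.~D'Angeli, D.~Perego and E.~Rodaro. \emph{A graph-theoretical characterisation of subgroups of Thompson's group $V$}. arXiv:2608.02111 (2026).

\bibitem{CFTR} D.~D'Angeli, F.~Matucci, D.~Perego and E.~Rodaro. \emph{Context-free graphs and their transition groups}. Preprint (2024).

\bibitem{DS} F.~Dejean and M.-P.~Sch\"utzenberger. \emph{On a question of Eggan}. Information and Control 9 (1966).

\bibitem{vdDW} L.~van den Dries and A.~J.~Wilkie. \emph{Gromov's theorem on groups of polynomial growth and elementary logic}. J. Algebra 89 (1984).

\bibitem{HRRT} D.~F.~Holt, S.~Rees, C.~E.~R\"over and R.~M.~Thomas. \emph{Groups with context-free co-word problem}. J. London Math. Soc. 71 (2005).

\bibitem{Jaspars} H.~Jaspars. \emph{On context-free subgroups and R.~Thompson's group $V$}. arXiv:2608.01168 (2026).

\bibitem{Lehnert} J.~Lehnert. \emph{Gruppen von quasi-Automorphismen}. PhD thesis, Goethe-Universit\"at Frankfurt (2008).

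\bibitem{LS} J.~Lehnert and P.~Schweitzer. \emph{The co-word problem for the Higman--Thompson group is context-free}. Bull. London Math. Soc. 39 (2007).

\bibitem{MS} D.~E.~Muller and P.~E.~Schupp. \emph{Groups, the theory of ends, and context-free languages}. J. Comput. System Sci. 26 (1983).

\bibitem{Ogden} W.~Ogden. \emph{A helpful result for proving inherent ambiguity}. Math. Systems Theory 2 (1968).

\bibitem{Pierre} L.~Pierre. \emph{Rational indexes of generators of the cone of context-free languages}. Theoret. Comput. Sci. 95 (1992).

\bibitem{Rover} C.~E.~R\"over. \emph{Constructing finitely presented simple groups that contain Grigorchuk groups}. J. Algebra 220 (1999).

\bibitem{Woess} W.~Woess. \emph{Random walks on infinite graphs and groups}. Cambridge University Press (2000).

\end{thebibliography}

\end{document}
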